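\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\alg}[1]{\mathsf{#1}}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Back}{\mathrm{Back}}
\newcommand{\Exp}{\mathbb{E}}

\title{Distance Oracles for Time-Dependent Networks in Almost-Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Distance Oracles in Almost-Linear Space}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study distance oracles for sparse FIFO networks whose travel-times have bounded slopes and bounded asymmetry, the model of Kontogiannis and Zaroliagis. For all constants $\eps,\alpha\in(0,1]$ we give an oracle with stretch $1+\eps$, space $\Ot(\tau n^{1+\alpha})$ besides the network itself, and worst-case query time $\Ot(n^{1-\delta})$, where $\delta=\Omega(\alpha\eps/\log(2/\eps))$. The factor $\tau$ is, up to a logarithm, at most one plus the number of concavity-spoiling breakpoints. Their oracle has the same factor and needs $n^{2-O(\eps)}$ in place of $n^{1+\alpha}$ to reach sublinear query time.

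The result is new even for static graphs. Every connected undirected graph with $m$ edges and polynomially bounded weights has a $(1+\eps)$-approximate oracle with space $O(m+n^{1+\alpha})$ and query time $O(m/n^{\delta})$. For sparse graphs, the smallest space previously known for sublinear query time and any stretch below $2$ was about $n^{4/3}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A distance oracle is built once for a network and then reports the distance between any two given vertices. It is judged by its space, its query time and its \emph{stretch}, the worst ratio of the reported distance to the true one. Two oracles are always available: a table of all distances, and the network itself together with Dijkstra's algorithm. On a sparse network with $n$ vertices, the first takes quadratic space and the second takes at least linear time per query. We ask how much space must be spent before queries of stretch $1+\eps$ become polynomially faster than Dijkstra's algorithm.

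\subsection{Problem setting and motivation}

In a road network the time needed to cross an arc depends on when the arc is entered. A query therefore consists of an origin $o$, a destination $d$ and a departure-time $t_o$, and asks for the shortest travel-time $D[o,d](t_o)$. When leaving later never means arriving earlier (the \emph{FIFO property}), a time-dependent version of Dijkstra's algorithm, denoted $\alg{TDD}$, answers the query~\cite{Dreyfus}.

Space is the scarce resource in this setting. An exact travel-time function for a single pair can have $n^{\Theta(\log n)}$ pieces~\cite{FHS}. Approximate functions are much smaller, but whatever is stored for a pair of vertices is still multiplied by the number of departure-times that have to be told apart. An oracle that stores data for nearly all pairs pays this price nearly $n^2$ times.

\subsection{Related work and main challenge}

For static undirected graphs, Thorup and Zwick~\cite{TZ} achieve stretch $2t-1$ with space $O(tn^{1+1/t})$ and query time $O(t)$. With constant query time, stretch below $2$ needs almost quadratic space even on sparse graphs, under a conjecture on set intersection~\cite{PR}. This led to the study of sparse graphs with larger, but still sublinear, query time.

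In that regime stretch $2$ is possible in almost-linear space~\cite{AGH}; see~\cite{CLKR} for recent trade-offs at larger stretch. Stretch below $2$ was obtained by Porat and Roditty~\cite{PoR} and by Agarwal and Godfrey~\cite{AG}, and improved by Agarwal~\cite{Agarwal} and by Kadria and Roditty~\cite{KR}. The last paper reaches space close to $n^{4/3}$ for stretch $5/3$. For stretch $1+\eps$ and sublinear query time, all these oracles use $n^{2-O(\eps)}$ space. Bil\`o et al.~\cite{Bilo} obtain a similar trade-off for unweighted graphs of any density, with a constant additive error. They ask how small such an oracle can be if any sublinear query time is allowed.

Kontogiannis and Zaroliagis~\cite{KZ} carried the approach of~\cite{AG} over to directed time-dependent networks. They assume that travel-times have bounded slopes and that opposite trips take comparable times. Their oracle has space $\Ot((K^*+1)n^{2-x})$ and query time $n^{\Theta(x/\eps)}$, where $x$ is a parameter and $K^*$ counts the breakpoints at which the slope of an arc-delay increases. Under further assumptions, Kontogiannis, Wagner and Zaroliagis~\cite{KWZ} remove the factor $K^*$ and make the query time sublinear in the Dijkstra rank. Their space bound is also only slightly subquadratic.

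These $(1+\eps)$-approximate oracles have a common bottleneck. They store distances from $n^{1-x}$ landmarks, and explore about $1/\eps$ layers of balls with $n^x$ vertices each in search of a good landmark. Sublinear time then forces $x=O(\eps)$. The main challenge is to decide whether the space must really approach $n^2$ as the stretch approaches $1$.

\subsection{Our contribution}

We show that the space exponent can be arbitrarily close to $1$, for every stretch $1+\eps$ and under the same two assumptions as in~\cite{KZ}. Table~\ref{tab:results} compares the bounds, and Theorem~\ref{thm:main} gives the precise statement. The time-dependence enters through a factor $\tau$, defined in~\eqref{eq:tau}. It is $O(1)$ for static networks and never exceeds $K^*+1$ by more than a logarithmic factor.

\begin{table}[t]
\centering
\begin{tabular}{|l||c|c|c|}
\hline
Oracle & Stretch & Space & Query time\\
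\hline\hline
Static undirected \cite{AGH} & $2$ & $n^{2-x}$ & $n^{x}$\\
Static undirected \cite{Agarwal} & $1+1/t$ & $n^{2-x}$ & $n^{tx}$\\
Static undirected \cite{KR}, $x<1/3$ & $1+2/t$ & $n^{2-2x}$ & $n^{tx}$\\
Time-dependent \cite{KZ} & $1+\eps$ & $(K^*+1)\,n^{2-x}$ & $n^{\Theta(x/\eps)}$\\
\hline\hline
Static undirected [this paper] & $1+\eps$ & $n^{1+\alpha}$ & $n^{1-\delta}$\\
Time-dependent [this paper] & $1+\eps$ & $\tau\, n^{1+\alpha}$ & $n^{1-\delta}$\\
\hline
\end{tabular}
\medskip
\caption{Oracles for networks with $O(n)$ arcs, omitting logarithmic factors and the space of the input. In the last two rows $\alpha\in(0,1]$ is arbitrary and $\delta=\Omega(\alpha\eps/\log(2/\eps))$.}
\label{tab:results}
\end{table}

The theorem has three consequences for static graphs.
\begin{itemize}
\item[(i)] Weighted undirected graphs have $(1+\eps)$-approximate oracles with space $O(m+n^{1+\alpha})$ and query time $O(m/n^\delta)$.
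\item[(ii)] Unweighted graphs of any density have oracles with stretch $1+\eps$, constant additive error, space $O(n^{1+\alpha})$ and query time polynomially below $n$. This answers the question of~\cite{Bilo}.
\item[(iii)] For every constant $h$, reachability within $h$ arcs in sparse \emph{directed} graphs can be answered in almost-linear space and polynomially sublinear time.
\end{itemize}

Queries are deterministic, and the bounds on time and stretch hold for every query. In two respects our oracle is weaker than that of~\cite{KZ}. Its preprocessing takes polynomial rather than subquadratic time, and it reports travel-times but not paths. The exponent $\delta$ is small, and we make no claim of practicality.

The main new idea is to run the search from $o$ alongside searches from a few stored origins, and to let searches that come close to each other \emph{all} withdraw from that place. Several ingredients are borrowed. Pruning a search by means of other vertices goes back to least-element lists~\cite{Cohen}, the clusters of~\cite{TZ} and landmark-based $A^*$~\cite{GH}, and our symmetry argument is of the kind used in~\cite{Cohen}. Packing disjoint balls and hitting large balls with random landmarks are standard techniques. The detour through a landmark in Lemma~\ref{lem:heavy} follows the constant-approximation algorithm of~\cite{KZ}. Our choice of departure-times combines the slope-based sampling of~\cite{KWZ} with the splitting at breakpoints used in~\cite{FHS,KZ}.

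Section~\ref{sec:prelim} fixes the model and outlines the construction. Section~\ref{sec:sep} shows how to separate concurrent searches in sublinear time, and Section~\ref{sec:race} builds the search procedure on it. Sections~\ref{sec:prep} and~\ref{sec:query} give the preprocessing and query algorithms for one departure-time. Section~\ref{sec:main} derives the main results, and Section~\ref{sec:concl} lists open problems.

\section{Ingredients and Overview of Our Approach}
\label{sec:prelim}

\subsection{Notation}

Let $G=(V,A)$ be a strongly connected directed graph with $n\ge2$ vertices and $m\ge n$ arcs. The \emph{volume} $w(v)$ of a vertex is its in-degree plus its out-degree, and $w(X)=\sum_{v\in X}w(v)$. Thus $w(V)=2m$. We put $\lambda=\lfloor\log_2 n\rfloor+1$.

Each arc $uv$ has a positive, continuous, piecewise linear delay function $D[uv]$ of period $T$. Its arrival function $Arr[uv](t)=t+D[uv](t)$ is non-decreasing, which is the FIFO property. The arrival function $Arr[p]$ of a path $p$ is the composition of those of its arcs. We write $Arr[u,v]$ for the minimum over all paths from $u$ to $v$, and $D[u,v](t)=Arr[u,v](t)-t$. By FIFO, simple paths suffice.

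The delays have $K\ge m$ breakpoints in total per period, counting at least one for each arc. At $K^*$ of them, the \emph{concavity-spoiling} ones, the slope increases. Let $D_{\min}$ and $D_{\max}$ be the smallest and largest values of any arc-delay, so that $D_{\min}\le D[o,d](t)\le nD_{\max}$ for $o\neq d$. Define
\begin{equation}
\label{eq:tau}
\tau=1+\min\Big\{\frac{T}{D_{\min}},\ (K^*+1)\log\Big(2+\frac{T}{D_{\min}}\Big)\Big\}.
\end{equation}

We count unit-cost operations on real numbers and measure space in words. The notation $\Ot(\cdot)$ hides factors polynomial in $1/\eps$, in the constants $\mu,\zeta$ introduced below, and in the logarithms of $n$, $K$, $\tau$ and $D_{\max}/D_{\min}$. A run of $\alg{TDD}$ that settles a set $X$ takes time $\Ot(w(X))$, plus the time to read its sources. The same holds for the backward version of $\alg{TDD}$, which computes latest departure-times for a given deadline at a given vertex.

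\subsection{Facts about the travel-time metric}

We use the two assumptions of~\cite{KZ}. Their first assumption also bounds the slopes away from $-1$, which we do not need.

\medskip
\noindent\textbf{Assumption 1 (Bounded Travel-Time Slopes).} For some constant $\Lambda_{\max}\ge0$, all slopes of all functions $D[u,v]$ are at most $\Lambda_{\max}$.

\smallskip
\noindent\textbf{Assumption 2 (Bounded Opposite Trips).} For some constant $\zeta\ge1$, we have $D[u,v](t)\le\zeta\, D[v,u](t)$ for all $u,v$ and $t$.
\medskip

We round $\zeta$ up to an integer and set
\[
\mu=\lceil 1+\Lambda_{\max}\rceil,\qquad c=9\zeta\mu^8 .
\]
Static undirected graphs have $\mu=\zeta=1$.

Write $(u,s)\reach(v,t)$ if $Arr[u,v](s)\le t$, that is, if one can leave $u$ at time $s$ and be at $v$ by time $t$. Call $u$ and $v$ \emph{$(s,h)$-adjacent} if $(u,s)\reach(v,s+h)$ or $(v,s)\reach(u,s+h)$. Call them \emph{$(s,h)$-close} if they are joined by a chain of at most eight $(s,h)$-adjacent pairs.

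\begin{lemma}
\label{lem:facts}
For every $h\ge0$ the following hold.
\begin{itemize}
\item[(a)] The relation $\reach$ is transitive, and $(v,s)\reach(v,s+h)$.
\item[(b)] If $(u,s)\reach(v,t)$, then $(u,s+h)\reach(v,t+\mu h)$.
\item[(c)] If $(u,s)\reach(v,s+h)$, then $(v,s)\reach(u,s+\zeta h)$.
\item[(d)] If $u$ and $v$ are $(s,h)$-close, then $(u,s+h)\reach(v,s+ch)$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (a), (b) and (c) follow from FIFO, Assumption~1 and Assumption~2, respectively. For (d), let $y,z$ be $(s,h)$-adjacent. By (c) we have $(y,s)\reach(z,s+\zeta h)$. By (b), $(y,s+xh)\reach(z,s+(\zeta+\mu x)h)$ for all $x\ge0$. So, leaving $u$ at time $s+h$, we reach the $l$-th next vertex of the chain by time $s+x_lh$, where $x_0=1$ and $x_{l+1}=\zeta+\mu x_l$. By induction $x_l\le(l+1)\zeta\mu^l$, which is at most $c$ for $l\le8$.
\qed
\end{proof}

\subsection{Overview of our approach}

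Fix $\eps\in(0,1]$ and let $\theta=\eps/10$. Most of the paper concerns the following \emph{threshold problem}. A departure-time $t_0$ and a length $L>0$ are fixed in advance. Given $(o,d)$, we must answer \textsc{yes} if $D[o,d](t_0)\le L$, and \textsc{no} if $D[o,d](t_0)>(1+2\theta)L$.

Consider a destination $d$ and the set $S$ of origins that reach it in time. Start searches from many random members of $S$ and advance them in rounds. Before each round, searches that are close to each other give up the vertices concerned. We do this so that the territories they are about to explore have total volume $\Ot(mQ)$, where $Q$ is a parameter. We then keep only one search in every $Q^2$, and the round costs $\Ot(m/Q)$. The number of rounds is constant, so $Q^{O(1)}$ searches are enough. One of them starts at the query origin and is always kept. By symmetry, it costs no more on average than the others.

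The search from the query origin may give up a vertex of its own shortest path. If this is likely, then some vertex of that path is reached almost on time by a sizeable fraction of $S$. We store this vertex as an intermediate target for all those origins. Their trips become shorter, at the price of an error that is a $\theta$ fraction of the time saved. Few such targets are needed, and few random choices of competing origins handle all the remaining members of $S$.

The parameters are
\begin{equation}
\label{eq:params}
g=\Big\lceil\frac{2\mu c}{\theta}\Big\rceil,\qquad
k=\Big\lceil\frac{cg}{\theta}\Big\rceil,\qquad
r=\Big\lfloor 2g\ln\frac kg\Big\rfloor+1,\qquad
P=Q^{2r},
\end{equation}
where $Q\ge1$ is any integer with $Q^{2r+1}\le n$. In particular $P\le m/Q$. An increasing affine change of the time axis preserves FIFO and both assumptions. In Sections~\ref{sec:sep}--\ref{sec:query} we therefore take
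\[
t_0=0\qquad\text{and}\qquad L=k .
\]

\section{Separating Concurrent Searches}
\label{sec:sep}

Fix a time $s$ and a duration $h\ge0$. For $y\in V$ and $F\subseteq V$ let
\[
\In(y)=\{x:(x,s)\reach(y,s+h)\},\qquad
\Out(F)=\{y:\In(y)\cap F\neq\emptyset\}.
\]
We are given vertex sets $F_0,F_1,\dots$, the frontiers of several searches. We want to shrink them so that the sets $\Out(F_i)$ overlap little, deleting only vertices that are close to another frontier. There is no time to compute the sets $\Out(F_i)$. Instead we look for overlaps at a sparse sample of vertices, and each overlap found removes whole precomputed groups of vertices.

The precomputed structure is called a \emph{sieve} for $(s,h)$. For $0\le\kappa<\lambda$, let $Y_\kappa=\{y:2^\kappa\le|\In(y)|<2^{\kappa+1}\}$. These classes partition $V$, since $y\in\In(y)$. The sieve has two parts.

\smallskip
\noindent\emph{Cells.} Choose a maximal set $Z_\kappa\subseteq Y_\kappa$ such that the sets $\In(z)$, $z\in Z_\kappa$, are pairwise disjoint. Then $|Z_\kappa|\le n/2^\kappa$. For each $x\in\bigcup_{y\in Y_\kappa}\In(y)$, choose $y\in Y_\kappa$ with $x\in\In(y)$. By maximality some $z\in Z_\kappa$ has $\In(y)\cap\In(z)\neq\emptyset$, and we assign $x$ to one such $z$. The vertices assigned to the same $z$ form a \emph{cell of class $\kappa$}. Every vertex stores the names of its at most $\lambda$ cells.

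\smallskip
\noindent\emph{Sample.} Each $y\in Y_\kappa$ is sampled independently with probability
\[
p_y=\min\{1,\ w(y)/(2^\kappa Q)\}.
\]
For every sampled $y$ we store the list $\In(y)$. The total length of these lists is the \emph{sample size}. Its expectation is at most $\sum_y2w(y)/Q=4m/Q$.

\smallskip
A vertex set is \emph{contested} if it meets $F_i$ for at least two indices $i$. The algorithm $\alg{SEP}$ is given in Figure~\ref{fig:sep}. It treats the indices symmetrically: permuting the inputs permutes the outputs in the same way.

\begin{figure}[h]
\centering
\begin{tabular}{|rp{0.88\textwidth}|}
\hline
\multicolumn{2}{|l|}{$\alg{SEP}(F_0,F_1,\dots)$}\\
\hline\hline
1. & Mark every contested cell.\\
2. & For every $\kappa$ and every sampled $y\in Y_\kappa$ such that $\In(y)$ is contested, mark all cells of class $\kappa$ that meet $\In(y)$.\\
3. & Return the sets $F'_i=\{x\in F_i: x\text{ lies in no marked cell}\}$.\\
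\hline
\end{tabular}
\caption{The separation algorithm.}
\label{fig:sep}
\end{figure}

\begin{lemma}[Separation]
\label{lem:sep}
For any sets $F_0,F_1,\dots$ the following hold.
\begin{itemize}
\item[(a)] $\alg{SEP}$ takes time $\Ot(1)$ per input set, per input element and per unit of sample size.
\item[(b)] Every $x\in F_i\setminus F_i'$ is $(s,h)$-close to a vertex of $F_{i'}$ for some $i'\ne i$.
\item[(c)] If the sets are fixed before the sample is drawn, then
\[
\Exp\Big[\sum_i w(\Out(F'_i))\Big]\le 2m+\lambda nQ .
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) Go through the input and record, at each vertex and each cell encountered, up to two distinct indices $i$ such that $F_i$ meets it. Step 2 is then a scan of the stored lists, and step 3 is a second pass over the input.

(b) A vertex $x$ assigned to $z$ is joined to it by a chain $x,y,u,z$ with $u\in\In(y)\cap\In(z)$. Hence two vertices of one cell are joined by six adjacent pairs. Two vertices of one set $\In(y)$ are joined by two. A deleted vertex $x\in F_i$ lies in a cell that is contested or meets a contested set $\In(y)$. A contested set contains a vertex of $F_{i'}$ for some $i'\neq i$, and this vertex is joined to $x$ by at most eight adjacent pairs.

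(c) Let $\nu(y)$ be the number of indices $i$ with $F'_i\cap\In(y)\ne\emptyset$. The sum to be bounded is $\sum_yw(y)\nu(y)$. If $\In(y)$ is not contested then $\nu(y)\le1$, so these vertices contribute at most $2m$.

Now let $y\in Y_\kappa$ have $\In(y)$ contested. Every vertex of $\In(y)$ lies in a cell of class $\kappa$. For a vertex of $F'_i\cap\In(y)$ this cell is unmarked, so by step 1 it meets no $F_{i'}$ with $i'\neq i$. Thus $\nu(y)$ is at most the number of unmarked cells of class $\kappa$ that meet $\In(y)$.

For a cell $C$ of class $\kappa$, let $W_C$ be the total volume of the vertices $y\in Y_\kappa$ such that $\In(y)$ is contested and meets $C$. This number does not depend on the sample. By the previous paragraph, the remaining contribution is at most the sum of $W_C$ over the unmarked cells. The cell $C$ stays unmarked only if none of these $y$ is sampled. This has probability at most $\exp(-W_C/(2^\kappa Q))$; the probability is zero if some $p_y$ equals $1$. Since $xe^{-x}\le1$, the expected contribution of $C$ is at most $2^\kappa Q$. There are at most $n/2^\kappa$ cells in each of the $\lambda$ classes, which gives $\lambda nQ$.
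\qed
\end{proof}

\section{The Race Algorithm}
\label{sec:race}

The algorithm $\alg{RACE}$ runs $P$ searches, numbered $0,\dots,P-1$, from vertices $o_0,\dots,o_{P-1}$. All of them depart at time $0$, and $o_0$ is the query origin. A race has a \emph{level} $j\in\{0,\dots,k\}$, the time by which the searches should reach their targets. Its rounds are the intervals $[s_q,s_{q+1})$ defined by
\[
s_0=0,\qquad h_q=\Big\lfloor\frac{j-s_q}{g}\Big\rfloor,\qquad s_{q+1}=s_q+h_q ,
\]
for as long as $j-s_q\ge g$. Let $r_j\ge0$ be the number of rounds, so that $s_{r_j}>j-g$.

In every round $h_q\ge(j-s_q)/(2g)$. Hence round $q$ exists only if $g\le j-s_q\le ke^{-q/(2g)}$, and therefore $r_j\le r$. We put $P_q=Q^{2(r-q)}$. Round $q$ uses its own sieve, built for $(s_q,h_q)$. Figure~\ref{fig:race} gives the algorithm.

\begin{figure}[h]
\centering
\begin{tabular}{|rp{0.86\textwidth}|}
\hline
\multicolumn{2}{|l|}{$\alg{RACE}(j;o_0,\dots,o_{P-1})$}\\
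\hline\hline
1. & Give each search $i$ the single pending label $(o_i,0)$.\\
2. & For $q=0,\dots,r_j-1$:\\
2.1. & For each $i<P_q$, take out the pending labels $(v,t)$ of search $i$ with $t<s_{q+1}$. Let $F_i$ be the set of their vertices.\\
2.2. & Compute $(F'_i)_{i<P_q}$ by $\alg{SEP}$, using the sieve of round $q$.\\
2.3. & Stop all searches $i\ge P_{q+1}$.\\
2.4. & For each $i<P_{q+1}$, start a fresh run of $\alg{TDD}$. Its sources are the labels of search $i$ taken out in step 2.1 whose vertex is in $F'_i$. It settles the vertices reached before time $s_{q+1}$. Whenever an arc from a settled vertex arrives at its head $v$ at a time $t\ge s_{q+1}$, the pair $(v,t)$ becomes a pending label of search $i$.\\
3. & Return the \emph{trace}: all pairs $(v,t)$ that search $0$ ever had as a pending label, or such that it settled $v$ at time $t$.\\
\hline
\end{tabular}
\caption{A race of level $j$.}
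\label{fig:race}
\end{figure}

Search $0$ is never stopped, because $P_{q+1}\ge1$. Every pair $(v,t)$ produced by search $i$ satisfies $(o_i,0)\reach(v,t)$. At the start of round $q$, all pending labels have $t\ge s_q$.

\subsection{Correctness of $\alg{RACE}$}

Fix a destination $d$. A pair $(x,j)\in V\times\{0,\dots,k\}$ is \emph{admissible} if
\begin{equation}
\label{eq:adm}
(x,j)\reach\big(d,\ k+\theta(k-j)\big).
\end{equation}
So the earlier the pair, the later it may arrive at $d$, up to time $(1+\theta)k$. A pair $(y,j')$ is \emph{popular} for a nonempty set $S\subseteq V$ if at least $|S|/(8rP)$ vertices $o\in S$ satisfy $(o,0)\reach(y,j')$. Finally, let
\[
\Back(x,j)=\{v:(v,j-g)\reach(x,j)\}.
\]
A trace \emph{approaches} $(x,j)$ if it contains a pair $(v,t)$ with $v\in\Back(x,j)$ and $(v,t)\reach(x,j)$.

\begin{lemma}
\label{lem:survive}
Suppose that no admissible pair $(y,j')$ with $j'<j$ is popular for $S$. Let $(x,j)$ be admissible and let $(o_0,0)\reach(x,j)$. Fix any sieves, and draw $o_1,\dots,o_{P-1}$ independently and uniformly from $S$. Then, with probability at least $7/8$, the trace of $\alg{RACE}(j;o_0,\dots,o_{P-1})$ approaches $(x,j)$.
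\end{lemma}
\begin{proof}
Let $\pi$ be the path to $x$ in a $\alg{TDD}$ tree grown from $(o_0,0)$. It visits each of its vertices $v$ at the earliest possible time $t(v)=Arr[o_0,v](0)$, and $(v,t(v))\reach(x,j)$. For each round $q$ in which $\pi$ visits a vertex, let $y_q$ be the first vertex of $\pi$ with $t(y_q)\in[s_q,s_{q+1})$, and put $j_q=s_q+ch_q$. These pairs do not depend on $o_1,\dots,o_{P-1}$.

We first show that $(y_q,j_q)$ is admissible and that $j_q<j$. Since $j-s_q\ge gh_q$ and $g\ge2\mu c/\theta\ge2c$,
\begin{equation}
\label{eq:gain}
j-j_q\ \ge\ (g-c)h_q\ \ge\ gh_q/2\ \ge\ \mu ch_q/\theta\ >\ 0 .
\end{equation}
By Lemma~\ref{lem:facts}(a), $(y_q,s_q)\reach(x,j)\reach(d,k+\theta(k-j))$. By Lemma~\ref{lem:facts}(b), leaving $y_q$ at time $j_q$ instead brings us to $d$ by time $k+\theta(k-j)+\mu ch_q$. By~\eqref{eq:gain} this is at most $k+\theta(k-j_q)$, as required.

By hypothesis, none of these at most $r$ pairs is popular. A union bound over the pairs and the searches shows that, with probability at least $7/8$,
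\begin{equation}
\label{eq:event}
\text{no $i\ge1$ and no $q$ satisfy }(o_i,0)\reach(y_q,j_q).
\end{equation}
Assume~\eqref{eq:event}. Then $y_q$ is not deleted from $F_0$ in round $q$. Otherwise Lemma~\ref{lem:sep}(b) would give $i\ge1$ and a vertex $u\in F_i$ that is $(s_q,h_q)$-close to $y_q$. Lemma~\ref{lem:facts}(d) would then give $(o_i,0)\reach(u,s_q+h_q)\reach(y_q,j_q)$.

We claim that the following holds after $q$ rounds, for $q=0,\dots,r_j$. Search $0$ has settled each vertex $v$ of $\pi$ with $t(v)<s_q$ at time $t(v)$. Moreover, if $v$ is the first vertex of $\pi$ with $t(v)\ge s_q$, then $(v,t(v))$ is pending.

This is true for $q=0$. If $\pi$ visits no vertex in round $q$, the claim carries over unchanged. Otherwise the pending label is $(y_q,t(y_q))$, and it becomes a source in step 2.4. Search $0$ never reaches a vertex $v$ before time $Arr[o_0,v](0)$. So it settles $y_q$, and in turn each later vertex $v$ of $\pi$ with $t(v)<s_{q+1}$, at exactly the time $\pi$ visits it. Scanning the last of them creates the pending label of the next vertex of $\pi$, if there is one. This proves the claim.

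At the end, either $(x,t(x))$ is in the trace, or the trace contains $(v,t(v))$ for a vertex $v$ of $\pi$ with $t(v)\ge s_{r_j}>j-g$. In both cases the vertex lies in $\Back(x,j)$ by Lemma~\ref{lem:facts}(a), so the trace approaches $(x,j)$.
\qed
\end{proof}

\subsection{Complexity of $\alg{RACE}$}

Define the \emph{work} of a race as $P$, plus the sample sizes of its sieves, plus the volumes of the sets settled by all its runs of $\alg{TDD}$. Every label other than the initial ones is created by scanning an arc, and every label enters $\alg{SEP}$ at most once. By Lemma~\ref{lem:sep}(a), the race takes time $\Ot(1)$ per unit of work.

\begin{lemma}
\label{lem:work}
Let $o_0,\dots,o_{P-1}$ be independent and uniform in a nonempty set $S\subseteq V$. Let the samples of the sieves be independent of each other and of these vertices. Then the expected work of the race is at most
\[
W=r(\lambda+7)\,m/Q .
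\]
\end{lemma}
\begin{proof}
Consider round $q$, and let $X_i=w(\Out(F'_i))$ for $i<P_q$. The sets $F_i$ depend only on the starting vertices and on the samples of earlier rounds. Conditioning on these, Lemma~\ref{lem:sep}(c) gives $\sum_{i<P_q}\Exp[X_i]\le2m+\lambda nQ$.

Up to and including step 2.2 of round $q$, the algorithm has treated the searches $0,\dots,P_q-1$ alike. Permuting their starting vertices therefore permutes the values $X_i$, and it does not change the distribution of the input. So all $\Exp[X_i]$ with $i<P_q$ are equal, and
\[
\sum_{i<P_{q+1}}\Exp[X_i]\ \le\ \frac{2m+\lambda nQ}{Q^2}\ \le\ (\lambda+2)\frac mQ .
\]
In step 2.4, search $i$ leaves $F_i'$ no earlier than $s_q$ and settles only vertices reached before $s_q+h_q$. By FIFO, all of them lie in $\Out(F'_i)$. Adding the expected sample size, each round contributes at most $(\lambda+6)m/Q$. There are at most $r$ rounds, and $P\le m/Q$.
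\qed
\end{proof}

From now on a race is \emph{aborted}, and returns an empty trace, as soon as its next operation would raise the work above $8W$. Every race then takes time $\Ot(m/Q)$.

\section{Preprocessing Destination Summaries}
\label{sec:prep}

Let
\[
R=\lceil 8\ln(4n(k+1))\rceil,\qquad N=1+k(8rP\ln n+1).
\]
For every $j\in\{0,\dots,k\}$ and $b\in\{1,\dots,R\}$ we build a sequence $\Sigma_{j,b}$ of sieves, one for each round of a race of level $j$. All samples are independent. The sieves are shared by all destinations.

The \emph{summary} of a destination $d$ consists of admissible pairs, called \emph{hubs}, and of lists of $P-1$ vertices, called \emph{panels}. It is computed by the algorithm in Figure~\ref{fig:summary}. The algorithm maintains sets $S_0,\dots,S_k$ of origins. Each $o\in S_j$ has a current hub $(x,j)$ with $(o,0)\reach(x,j)$.

\begin{figure}[h]
\centering
\begin{tabular}{|rp{0.86\textwidth}|}
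\hline
\multicolumn{2}{|l|}{$\alg{SUMMARY}(d)$}\\
\hline\hline
1. & Store the hub $(d,k)$ and make it the current hub of every vertex of $S_k=\{o:(o,0)\reach(d,k)\}$. Let $S_j=\emptyset$ for $j<k$.\\
2. & For $j=k,k-1,\dots,0$: set $b=0$, and while $S_j\ne\emptyset$ do one of the following.\\
2.1. & \emph{Hub step.} If some admissible $(y,j')$ with $j'<j$ is popular for $S_j$, store it as a hub. Move every $o\in S_j$ with $(o,0)\reach(y,j')$ to $S_{j'}$, with current hub $(y,j')$.\\
2.2. & \emph{Panel step.} Otherwise increase $b$ by one, and report failure if $b>R$. Draw $o_1,\dots,o_{P-1}$ independently and uniformly from $S_j$, and store them as panel $(j,b)$. For every $o\in S_j$ run $\alg{RACE}(j;o,o_1,\dots,o_{P-1})$ with the sieves $\Sigma_{j,b}$. Remove $o$ from $S_j$ if the trace approaches its current hub.\\
\hline
\end{tabular}
\caption{Construction of the summary of a destination.}
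\label{fig:summary}
\end{figure}

\begin{lemma}
\label{lem:summary}
$\alg{SUMMARY}(d)$ stores at most $N$ hubs and at most $(k+1)R$ panels. It fails with probability at most $1/(4n)$.
\end{lemma}
\begin{proof}
Origins move only to lower levels, so $S_j$ does not grow while level $j$ is processed. A hub step multiplies $|S_j|$ by at most $1-1/(8rP)$. Hence each level $j\ge1$ has at most $8rP\ln n+1$ hub steps, and level $0$ has none. The bound on the panels is immediate.

Consider panel step $(j,b)$ and condition on the execution of $\alg{SUMMARY}(d)$ so far. That execution has not used $\Sigma_{j,b}$, so these samples still have their original distribution. For the analysis, draw $o$ uniformly from $S_j$, independently of the panel. By Lemma~\ref{lem:work} and Markov's inequality, the race from $o$ is aborted with probability at most $1/8$. No hub step was possible, so Lemma~\ref{lem:survive} applies: if run to its end, the race fails to approach the current hub of $o$ with probability at most $1/8$.

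The expected fraction of $S_j$ left after the step is thus at most $1/4$. So with probability at least $1/2$ the step removes at least half of $S_j$. After $\lambda$ such steps $S_j$ is empty. Since $R\ge4\lambda$, Hoeffding's inequality bounds the probability of failure at level $j$ by
\[
\Pr[\mathrm{Bin}(R,1/2)<R/4]\ \le\ e^{-R/8}\ \le\ \frac1{4n(k+1)} .
\]
A union bound over the $k+1$ levels completes the proof.
\qed
\end{proof}

A trace that approaches a hub $(x,j)$ still has to be connected to it. Call a pair $(x,j)$ \emph{light} if $w(\Back(x,j))\le m/(QN)$, and \emph{heavy} otherwise. For a light hub, the query can afford a backward search. For heavy hubs we use landmarks.

Draw $\lceil2QN\ln(2n(k+1))\rceil$ \emph{landmarks} independently, choosing $v$ with probability $w(v)/(2m)$. A given heavy pair has no landmark in $\Back(x,j)$ with probability at most $1/(2n(k+1))$. So with probability at least $1/2$ every heavy pair has one, and we repeat until this is the case. With each heavy hub we store one landmark $\ell(x,j)\in\Back(x,j)$. We also store $Arr[o,\ell](0)$ for all vertices $o$ and all landmarks $\ell$.

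\begin{theorem}
\label{thm:prep}
The sieves, the summaries of all destinations and the landmark data can be computed in expected time $\Ot(n^2m)$, so that they occupy $\Ot(nQ^{2r+1}+m/Q)$ space.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:summary}, some destination fails with probability at most $1/4$. There are at most $(k+1)Rr=\Ot(1)$ sieves, and their total sample size exceeds four times its expectation with probability at most $1/4$. In either event we start again, so at most two attempts are needed in expectation.

After a successful attempt the sieves occupy $\Ot(n+m/Q)$ space and the summaries $\Ot(nP)$. The landmark table occupies $\Ot(nQN)=\Ot(nQ^{2r+1})$.

For the running time, compute $Arr[u,v](j)$ for all $u,v$ and all integers $j\in[-g,k]$, in time $\Ot(nm)$. These values determine the sets $\In(y)$ and $\Back(x,j)$ and the admissible pairs. For one destination, keep for each pair the number of origins in the current set $S_j$ that reach it. Each origin enters and leaves at most $k+1$ sets, so the counters cost $\Ot(n^2)$ in total. Scanning them in each of the $\Ot(P)$ steps costs $\Ot(nP)$. The $\Ot(n)$ races cost $\Ot(nm)$. Summing over the destinations gives the bound.
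\qed
\end{proof}

\section{Threshold Query Algorithm}
\label{sec:query}

The \emph{Threshold Query Algorithm} ($\alg{TQA}$) does not know which panel removed the origin during preprocessing, so it tries them all. It then tests every hub. For a level $j$, put $j^+=j-g+(\zeta+\mu)g$. Figure~\ref{fig:tqa} gives the algorithm.

\begin{figure}[h]
\centering
\begin{tabular}{|rp{0.88\textwidth}|}
\hline
\multicolumn{2}{|l|}{$\alg{TQA}(o,d)$}\\
\hline\hline
1. & For every panel $(j,b)$ of $d$, with vertices $o_1,\dots,o_{P-1}$, run $\alg{RACE}(j;o,o_1,\dots,o_{P-1})$ with the sieves $\Sigma_{j,b}$. For each vertex $v$ occurring in some trace, let $f(v)$ be the smallest time with which it occurs.\\
2. & For every light hub $(x,j)$ of $d$, run $\alg{TDD}$ backwards from $(x,j)$ down to time $j-g$. For each $v\in\Back(x,j)$ this gives the latest time $t$ with $(v,t)\reach(x,j)$. Return \textsc{yes} if $f(v)$ is defined and $f(v)\le t$.\\
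3. & For every heavy hub $(x,j)$ of $d$, return \textsc{yes} if $Arr[o,\ell(x,j)](0)\le j^+$.\\
4. & Return \textsc{no}.\\
\hline
\end{tabular}
\caption{The query algorithm for the threshold problem.}
\label{fig:tqa}
\end{figure}

\subsection{Correctness of $\alg{TQA}$}

The next lemma shows that a landmark can stand in for a heavy hub.

\begin{lemma}
\label{lem:heavy}
If $(x,j)$ is admissible and $\ell\in\Back(x,j)$, then
\[
(x,j)\reach(\ell,j^+)\reach(d,(1+2\theta)k).
\]
\end{lemma}
\begin{proof}
We have $(\ell,j-g)\reach(x,j)$. Lemma~\ref{lem:facts}(c) gives $(x,j-g)\reach(\ell,j-g+\zeta g)$, and Lemma~\ref{lem:facts}(b) with $h=g$ gives $(x,j)\reach(\ell,j^+)$.

By admissibility, $(\ell,j-g)\reach(d,(1+\theta)k)$. Leaving $\ell$ at time $j^+$ instead delays this bound by at most $\mu(\zeta+\mu)g\le cg\le\theta k$.
\qed
\end{proof}

\begin{theorem}
\label{thm:correct}
$\alg{TQA}(o,d)$ returns \textsc{yes} if $D[o,d](0)\le k$, and \textsc{no} if $D[o,d](0)>(1+2\theta)k$.
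\end{theorem}
\begin{proof}
If step 2 returns \textsc{yes}, then $(o,0)\reach(v,f(v))\reach(x,j)\reach(d,(1+\theta)k)$. If step 3 does, then $(o,0)\reach(d,(1+2\theta)k)$ by Lemma~\ref{lem:heavy}. This proves the second assertion.

Now let $D[o,d](0)\le k$. Then $o$ was initially in $S_k$. All sets are empty when $\alg{SUMMARY}(d)$ ends, and hub steps only move origins between them. So $o$ was removed in some panel step $(j,b)$, because its trace approached a stored hub $(x,j)$. A race is deterministic once its panel and sieves are fixed, so step 1 reproduces that trace. If the hub is light, step 2 returns \textsc{yes}. If it is heavy, then $(o,0)\reach(x,j)\reach(\ell(x,j),j^+)$ by Lemma~\ref{lem:heavy}, and the test in step 3 succeeds.
\qed
\end{proof}

\subsection{Complexity of $\alg{TQA}$}

\begin{theorem}
\label{thm:time}
$\alg{TQA}$ takes time $\Ot(m/Q)$ on every query.
\end{theorem}
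\begin{proof}
Step 1 runs at most $(k+1)R=\Ot(1)$ races, each in time $\Ot(m/Q)$, and keeps $f$ in a search tree. Step 2 runs at most $N$ backward searches, each over volume at most $m/(QN)$. Going through the hubs and performing the table lookups of step 3 takes time $\Ot(N)=\Ot(P)$, and $P\le m/Q$.
\qed
\end{proof}

\section{Main Results}
\label{sec:main}

We return to the original time axis. To handle arbitrary departure-times, we show that one short list of them represents all pairs of vertices at once.

\begin{lemma}
\label{lem:times}
One can compute $O(\mu\tau/\theta)$ times $0=a_0<a_1<\dots<T$ with the following property. If $a_i$ is the last of them not exceeding $t\in[0,T)$, then for all $o\ne d$,
\[
\frac{D[o,d](a_i)}{1+\theta}\ \le\ D[o,d](t)\ \le\ (1+\theta)\,D[o,d](a_i).
\]
\end{lemma}
\begin{proof}
Let $B$ consist of $0$, $T$ and the times in $(0,T)$ of the concavity-spoiling breakpoints. Let $\xi(t)$ be the distance from $t$ to $B$, and let $\chi(t)=\max\{\xi(t),D_{\min}\}$. We claim that, at every $t\in[0,T)$, the right derivative of $\ln D[o,d]$ has absolute value at most $4\mu/\chi(t)$.

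Write $D=D[o,d](t)$ and $\xi=\xi(t)$. By FIFO and Assumption~1, the slopes of $D[o,d]$ lie in $[-\mu,\mu]$. If $D\ge\xi/2$, then $D\ge\chi(t)/2$ and the claim follows.

Otherwise $\chi(t)=\xi>2D$. The function $Arr[o,d]$ is a minimum of finitely many piecewise linear functions, so its right derivative at $t$ is that of $Arr[p]$ for some path $p$ that is optimal at $t$. Let $f_l$ be the delay function of the $l$-th arc of $p$, entered at time $u_l\in[t,t+\xi/2]$. On $[u_l-\xi/2,u_l+\xi/2]$ the function $f_l$ is concave and positive. Its right derivative therefore satisfies $|f_l'(u_l)|\le2f_l(u_l)/\xi$. Hence $\sigma=\sum_l|f'_l(u_l)|\le2D/\xi\le1$. The chain rule holds for right derivatives of non-decreasing piecewise linear functions, so the right derivative of $D[o,d]$ has absolute value
\[
\Big|\prod_l\big(1+f'_l(u_l)\big)-1\Big|\ \le\ e^\sigma-1\ \le\ 2\sigma\ \le\ \frac{4D}{\xi}.
\]
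This proves the claim.

Now set $a_{i+1}=a_i+\theta\chi(a_i)/(16\mu)$, as long as this is less than $T$. The function $\chi$ is $1$-Lipschitz, so during one step it stays within a factor $2$ of $\chi(a_i)$. The integral of $4\mu/\chi$ over a full step thus lies between $\theta/8$ and $\theta/2$, and over the final interval up to $T$ it is at most $\theta/2$. As $\theta/2\le\ln(1+\theta)$, the approximation property follows.

The number of times is at most $1+(32\mu/\theta)\int_0^T dt/\chi(t)$. This integral is at most $T/D_{\min}$. Splitting $[0,T]$ at the points of $B$, it is also at most $2(K^*+1)(1+\ln(1+T/D_{\min}))$. So it is $O(\tau)$.
\qed
\end{proof}

The following theorem is our main result.

\begin{theorem}
\label{thm:main}
Let $G$ be a time-dependent FIFO network with $n$ vertices and $m$ arcs that satisfies Assumptions~1 and~2. For all $\eps,\alpha\in(0,1]$ there is a number
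\[
\delta=\Omega\Big(\frac{\alpha\,\eps}{\zeta\mu^9\log(2\zeta\mu/\eps)}\Big)
\]
and an oracle that answers every query $(o,d,t_o)$ deterministically with a value between $D[o,d](t_o)$ and $(1+\eps)D[o,d](t_o)$. It has
\begin{itemize}
\item[(i)] space $\Ot\big(\tau(n^{1+\alpha}+m/n^\delta)\big)$, in addition to the $O(K)$ words of the network;
\item[(ii)] worst-case query time $\Ot(m/n^\delta)$;
\item[(iii)] expected preprocessing time $\Ot(K+\tau n^2m)$.
\end{itemize}
For $m=O(n)$, the additional space is $\Ot(\tau n^{1+\alpha})$ and the query time is $\Ot(n^{1-\delta})$.
\end{theorem}
\begin{proof}
Let $\delta=\alpha/(2r+1)$ and $Q=\lfloor n^\delta\rfloor$. By~\eqref{eq:params}, $r=O(\zeta\mu^9\eps^{-1}\log(2\zeta\mu/\eps))$. Also $Q\ge n^\delta/2$ and $Q^{2r+1}\le n^\alpha\le n$.

Let $L_z=(1+\theta)^zD_{\min}$ for $z=0,1,\dots$, up to the first value that is at least $nD_{\max}$. Build the structure of Theorem~\ref{thm:prep} for each time $a_i$ of Lemma~\ref{lem:times} and each length $L_z$. These $\Ot(\tau)$ structures share one copy of the network. This gives (i) and (iii).

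For a query with $o=d$, return $0$. Otherwise reduce $t_o$ modulo $T$ and find the last $a_i\le t_o$ by binary search. Run $\alg{TQA}(o,d)$ in all the structures for $a_i$, and let $z$ be the smallest index that gives \textsc{yes}. It exists, because the largest length always does. Return
\[
E=(1+\theta)(1+2\theta)L_z .
\]
There are $\Ot(1)$ lengths, so Theorem~\ref{thm:time} gives (ii).

Write $D=D[o,d](t_o)$ and $D'=D[o,d](a_i)$. By Theorem~\ref{thm:correct}, $D'\le(1+2\theta)L_z$. Moreover $L_z\le(1+\theta)D'$: either $z=0$ and $L_0\le D'$, or the answer for $L_{z-1}$ was \textsc{no} and $L_{z-1}<D'$. Together with Lemma~\ref{lem:times} this gives
\[
D\ \le\ (1+\theta)D'\ \le\ E\ \le\ (1+\theta)^3(1+2\theta)D\ \le\ e^{\eps/2}D\ \le\ (1+\eps)D .
\]
\qed
\end{proof}

We close with the consequences for static graphs. In all three, $\eps$ and $\alpha$ are constants in $(0,1]$, and the oracles are built in expected polynomial time.

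\begin{corollary}
\label{cor:static}
Every connected simple undirected graph with positive edge weights of polynomially bounded ratio has an oracle with stretch $1+\eps$, space $O(m+n^{1+\alpha})$ and query time $O(m/n^\delta)$, where $\delta=\Omega(\alpha\eps/\log(2/\eps))$.
\end{corollary}
\begin{proof}
Replace each edge by two opposite arcs of constant delay, and take $T=D_{\min}$. Then $\mu=\zeta=1$, $\tau\le2$ and $K=O(m)$. Apply Theorem~\ref{thm:main} with $\alpha/2$, and halve the resulting $\delta$ to absorb the logarithmic factors.
\qed
\end{proof}

\begin{corollary}
\label{cor:dense}
There are constants $\beta$ and $\delta>0$, depending only on $\eps$ and $\alpha$, such that every connected unweighted undirected graph has an oracle with space $O(n^{1+\alpha})$ and query time $O(n^{1-\delta})$ that reports each distance $D$ as a value in $[D,(1+\eps)D+\beta]$.
\end{corollary}
\begin{proof}
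Elkin and Peleg~\cite{EP} prove that for all constants $\eps',\eta>0$ there is a constant $\beta'$ with the following property. Every unweighted undirected graph has a spanning subgraph with $O(n^{1+\eta})$ edges, computable in polynomial time, in which each distance $D$ grows to at most $(1+\eps')D+\beta'$. Let $\eps'=\eps/3$, and let $\delta'$ be the exponent of Corollary~\ref{cor:static} for $\eps'$ and $\alpha$. Take $\eta=\min\{\alpha,\delta'/2\}$ and apply Corollary~\ref{cor:static} to the subgraph. The claim follows with $\beta=2\beta'$ and $\delta=\delta'/2$.
\qed
\end{proof}

For fixed $\beta$, the usual counting argument on graphs of large girth (see~\cite{TZ}) shows that $n^{1+\Omega(1/\beta)}$ bits are necessary. So in the question of~\cite{Bilo}, every space exponent above $1$ is achievable and the exponent $1$ is not.

\begin{corollary}
\label{cor:reach}
For every constant $h\ge1$ there is $\delta=\Omega(\alpha/(h\log 2h))$ with the following property. Every simple directed graph with $n$ vertices and $m\ge n$ arcs has a data structure of size $O(m+n^{1+\alpha})$ that decides in time $O(m/n^\delta)$ whether a given vertex $u$ has a path of at most $h$ arcs to a given vertex $v$.
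\end{corollary}
\begin{proof}
Form an undirected graph on $V\times\{0,\dots,h\}$. Join $(x,i)$ and $(y,i+1)$ by an edge of weight $1$ whenever $xy$ is an arc or $x=y$. To make the graph connected, join one new vertex to all the others by edges of weight $h+2$. The distance from $(u,0)$ to $(v,h)$ is $h$ if the required path exists, and at least $h+2$ otherwise. Apply Corollary~\ref{cor:static} with $\eps=1/h$.
\qed
\end{proof}

For this problem Goldstein et al.~\cite{GKLP} obtained space $\Ot(m^2/t^{2/(h-1)})$ with query time $t$, and conjectured that this is optimal. Zhao, Deep and Koutris~\cite{ZDK} found better trade-offs. Corollary~\ref{cor:reach} shows that the space needed for sublinear query time does not drift towards $m^2$ as $h$ grows.

\section{Conclusions}
\label{sec:concl}

Under bounded slopes and bounded opposite trips, $n^{\alpha}$ words per vertex and per representative departure-time suffice to answer every $(1+\eps)$-approximate query in a sparse network polynomially faster than Dijkstra's algorithm. This holds for every $\alpha>0$. A smaller $\eps$ reduces the speed-up but does not force a larger space exponent.

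Several questions remain. We do not know whether $\delta$ can be made independent of $\eps$, or whether the query time can be made sublinear in the Dijkstra rank within the same space. It would be useful to report paths and to speed up the preprocessing. Finally, Lemma~\ref{lem:facts}(d) relies on Assumption~2, and we do not know whether almost-linear space permits sublinear query time in arbitrary sparse directed graphs, even for reachability.

\end{document}
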